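\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\newtheorem*{notat}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\f}{\varphi}
\newcommand{\mf}{\mathfrak}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Almost fixed-point-free automorphisms]{Finite groups with an almost fixed-point-free automorphism of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Finite group, Lie ring, automorphism, fixed points, derived length}
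\subjclass{Primary 20D45; secondary 17B40, 20D15, 20F50}

\begin{abstract}
Let $\f$ be an automorphism of order $n$ of a finite group $G$, and let $m=|C_G(\f)|$. We prove that $G$ has a characteristic soluble subgroup $H$ whose derived length is bounded in terms of $n$ alone and whose index is bounded in terms of $m$ and $n$. The index of $H$ in the soluble radical is at most quasipolynomial in $m$. This removes both the restriction on the order and the nilpotency hypothesis from a theorem of Khukhro, Makarenko and Shumyatsky on automorphisms of $2$-power order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\f$ be an automorphism of order $n$ of a finite group $G$, and let $m=|C_G(\f)|$. If $\f$ has few fixed points, one expects $G$ to be close to a soluble group whose complexity depends only on $n$. The first step is a theorem of Hartley \cite{har}, which rests on the classification of finite simple groups: the soluble radical of $G$ has $(m,n)$-bounded index. (A quantity is \emph{$(a,b,\dots)$-bounded} if some function of $a,b,\dots$ is an upper bound for it.)

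For soluble groups the next invariant is the Fitting height. It is $n$-bounded when $m=1$, by Dade's theorem \cite{dad}; see Ercan and G\"ulo\u{g}lu \cite{eg} for the sharp bound in odd order. A subgroup of $(m,n)$-bounded index and $n$-bounded Fitting height was found by Hartley and Isaacs \cite{hi} when $n$ is coprime to $|G|$, and by Hartley and Turau \cite{ht} when $n$ is a prime power. For arbitrary $n$, Khukhro \cite{kh25} recently bounded the Fitting height in terms of both $m$ and $n$. He asked whether the dependence on $m$ can be confined to the index.

Much less has been published about the derived length. For $m=1$ it was bounded by Higman \cite{hig} when $n$ is prime, and by Kov\'acs \cite{kov} when $n=4$. These results were extended to arbitrary $m$, with a subgroup of $(m,n)$-bounded index, by Khukhro \cite{kh90} and by Makarenko and Khukhro \cite{mk06}. The case of $p$-automorphisms of $p$-groups is due to Shalev \cite{sha} and Khukhro \cite{kh93}. For other orders the question is recorded as open, even for $m=1$, in \cite{kh25} and \cite{bm}.

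The corresponding questions for Lie rings were answered by Kreknin \cite{kr} and by Makarenko and Khukhro \cite{mk04}. Their theorems do not transfer directly to groups, because the associated Lie ring of a nilpotent group may have smaller derived length than the group.

Khukhro, Makarenko and Shumyatsky \cite{kms} overcame this difficulty under two further assumptions: $n$ is a power of $2$, and $C_G(\f^{n/2})$ is nilpotent of class $c$. They obtained a characteristic subgroup of $(m,n,c)$-bounded index and $(n,c)$-bounded derived length. We show that neither assumption is needed, and we estimate the index.

\begin{theorem}\label{main}
For every positive integer $n$ there are numbers $f(n)$ and $c(n)$ with the following property. If a finite group $G$ has an automorphism of order $n$ with exactly $m$ fixed points, then $G$ has a characteristic soluble subgroup $H$ of derived length at most $f(n)$ and of $(m,n)$-bounded index. Moreover, the index of $H$ in the soluble radical of $G$ is at most
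$$
m^{(\log_2 2m)^{c(n)}}.
$$
\end{theorem}

No coprimeness is assumed, and the classification is used only through Hartley's theorem. The index cannot grow more slowly than a power of $m$; we have not decided whether a power of $m$ suffices (Remark~\ref{sharp}).

\begin{corollary}\label{lf}
If an element of order $n$ in a locally finite group $G$ has centralizer of finite order $m$, then $G$ has a characteristic soluble subgroup of finite $(m,n)$-bounded index and of derived length at most $f(n)$.
\end{corollary}

The proof studies the action of $G$ on modules. For a $p$-group we use induction on the number of eigenvalues of $\f$ that occur in a module with large multiplicity. Let $\ell_a$ be the nilpotency index of the action of $\gamma_a(M)$, for a suitable normal subgroup $M$. Commutative algebra shows that $\ell_a$ decreases at most polynomially in $a$. The solubility of associated Lie rings shows that it decreases exponentially as long as it is large. Hence it is bounded.

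Conventions and quoted results are collected in \S\,\ref{s2}. In \S\,\ref{s3} we derive a polynomial form of the theorem of \cite{mk04} from its qualitative statement. The lemmas on modules are in \S\,\ref{s4}. Theorem~\ref{main} is proved in \S\,\ref{s5}, first for $p$-groups and then in general. In both cases the reduction to abelian and class two normal subgroups or ideals follows the pattern of Hall and Higman \cite{hh}.

\section{Preliminaries}\label{s2}

Operators act on the right and commutators are left-normed. We write $[A,{}_uB]$ for $[A,B,\dots,B]$ with $u$ entries $B$. The commutator of weight $2^k$ defining solubility of derived length $k$ is denoted by $\delta_k$.

\begin{definition*}
Fix $m$ and $n$. A number is \emph{bounded} if it is $n$-bounded. A non-negative number is \emph{small} if it is at most $P(\log_2m)$, where $P$ is a polynomial with zero constant term that depends only on $n$.

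A finite group is \emph{good} if it has a normal soluble subgroup of bounded derived length whose index has small logarithm. A finite soluble group $G$ with a given automorphism $\f$ is \emph{admissible} if $\f^n=1$ and $|C_G(\f)|\le m$.
\end{definition*}

The polynomials implicit in the conclusion of a statement may depend on those in its hypothesis; the bounded numbers do not depend on them. Sums, products and bounded multiples of small numbers are small. If $m=1$, then small means zero. If $m>1$, then all bounded numbers are small.

Admissibility is inherited by $\f$-invariant sections, since $|C_{G/N}(\f)|\le|C_G(\f)|$ for every normal $\f$-invariant subgroup $N$.

\begin{notat}
When a prime $p$ is fixed, $e$ denotes the $p'$-part of $n$, and $\f=\sigma\tau$ is the decomposition into the $p'$-part $\sigma$ and the $p$-part $\tau$. Let $\OO=\Z_p[\omega]$, where $\Z_p$ is the ring of $p$-adic integers and $\omega$ is a primitive $e$th root of unity. This is a discrete valuation ring, unramified over $\Z_p$.

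The \emph{rank} of a finite $\OO$-module is its minimal number of generators. The \emph{corank} of a submodule is the rank of the quotient. Rank does not increase in sections, and every generating set contains one whose size is the rank.

If $\sigma$ acts on an $\OO$-module $V$, then $V=\bigoplus_{j\in\Z/e\Z}V_j$, where $\sigma$ acts on $V_j$ as $\omega^j$. Elements of $V_j$ are \emph{homogeneous of degree} $j$, and $\sigma$-invariant submodules are also called homogeneous. The \emph{support} of $V$ is $\{j\mid V_j\ne0\}$.
\end{notat}

If $\f$ acts on a finite abelian $p$-group $A$, then
\begin{equation}\label{rk}
\operatorname{rank}\,(A\otimes\OO)_0=\operatorname{rank}C_A(\sigma)\le n\log_2|C_A(\f)|.
\end{equation}
Indeed, $\tau$ has at most $\log_p|C_A(\f)|$ Jordan blocks on the socle of $C_A(\sigma)$, each of size at most $n$.

\begin{theorem}\label{lie}
There is a bounded number $k$ with the following properties. Let $L$ be a $(\Z/e\Z)$-graded Lie ring, where $e\le n$.

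{\rm(a) (Kreknin \cite{kr})} $L^{(k)}$ lies in the ideal generated by $L_0$.

{\rm(b) (Makarenko--Khukhro \cite[Corollary~2]{mk04})} If $L_0$ is finite, then $L$ has an ideal of finite index and of derived length at most $k$.

{\rm(c) (Kreknin; see \cite[Ch.~7]{kh98})} If $\f$ is an automorphism of a finite Lie ring $A$ with $\f^n=1$, and $q$ is a multiple of $n|C_A(\f)|$, then $(qA)^{(k)}=0$.
\end{theorem}

The letter $k$ keeps this meaning throughout.

\begin{theorem}[Khukhro--Makarenko \cite{km07}, with the estimate of \cite{klm}]\label{char}
If a group has a normal subgroup of finite index $2^x$ and derived length $d$, then it has a characteristic subgroup of derived length at most $d$ and index at most $2^{P(x)}$, where $P$ is the $(2^d-1)$-fold iterate of $x(x+1)$.
\end{theorem}

We shall need the following special case of Theorem~\ref{main}.
\begin{equation}\label{F}
\text{An admissible group with $C_G(\f)=1$ has bounded derived length.}\tag{F}
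\end{equation}
Everything up to Corollary~\ref{nilp} is to be read first with $m=1$. In that case \eqref{F} is never used, and Corollary~\ref{nilp} establishes it. It is then available for $m>1$.

\begin{lemma}\label{good}
{\rm(a)} Subgroups and quotients of good groups are good. So is an extension of a good group by a good group.

{\rm(b)} Let $G$ be admissible, and let $\mathcal N$ be a $\f$-invariant family of normal subgroups such that the groups $G/N$, $N\in\mathcal N$, are good with the same bounds. Then $G/\bigcap_{N\in\mathcal N}N$ is good.
\end{lemma}

\begin{proof}
(a) Only extensions need comment. Let $N$ and $G/N$ be good. By Theorem~\ref{char}, the subgroup $N_1$ showing that $N$ is good may be taken characteristic. Let $H/N$ be the corresponding subgroup of $G/N$. Then $H\cap C_G(N/N_1)$ is as required, because $\log_2|\operatorname{Aut}(N/N_1)|\le(\log_2|N/N_1|)^2$.

(b) For $m=1$ good means soluble of bounded derived length, and the assertion is clear. In general we may assume that $\bigcap N=1$. Some intersection of at most $\log_2m$ members of $\mathcal N$ meets $C_G(\f)$ trivially. Let $K$ be the intersection of their $\f$-orbits. Then $G/K$ embeds in a direct product of a small number of good groups, so it is good. The group $K$ is good by \eqref{F}, and (a) applies.
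\end{proof}

\section{Lie rings}\label{s3}

\begin{proposition}\label{poly}
There is a polynomial $P$ with zero constant term, depending only on $n$, with the following property. If $L$ is a $(\Z/e\Z)$-graded Lie ring of $p$-power order and $|L_0|=p^r$, then $\delta_{2k}$ vanishes on an additive subgroup of index at most $p^{P(r)}$.
\end{proposition}

We first turn Theorem~\ref{lie}(b) into an identity. Put $w=2^k$. Take variables $a_i,b_i$ for $1\le i\le w$, and finitely many further variables $x_{il}$. Give them degrees in $\Z/e\Z$ so that $\deg b_i=-\deg a_i\ne0$, and put
$$
y_i=[a_i,b_i,x_{i1},x_{i2},\dots].
$$
A commutator in distinct variables is \emph{split at $i$} if it has degree $0$ and involves exactly one of $a_i,b_i$.

\begin{lemma}\label{split}
If the variables take values in a finite Lie ring and all split commutators vanish, then $\delta_k(y_1,\dots,y_w)=0$.
\end{lemma}

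\begin{proof}
Let $q$ be the additive exponent of the ring. Let $F$ be the free Lie algebra over $\Z/q\Z$ on the variables, factored by the ideal generated by the split commutators and the commutators with a repeated variable. Since $\delta_k(y_1,\dots,y_w)$ is multilinear, it suffices to show that it vanishes in $F$. We have $F=\bigoplus F_\Sigma$, where $F_\Sigma$ is spanned by the commutators whose set of variables is $\Sigma$.

Let $\Lambda_i$ be the commutative ring with $\Z$-basis $1,u_j,u_j^*,z_i$ $(j=1,2,\dots)$, where $u_ju_j^*=z_i$ and all other products of non-identity basis elements are zero. In $\Lambda=\bigotimes_i\Lambda_i$ let $\Lambda_\Sigma$ be the tensor product whose $i$th factor is spanned by $1$, the $u_j$, the $u_j^*$, or $z_i$, according as $\Sigma\cap\{a_i,b_i\}$ is $\varnothing$, $\{a_i\}$, $\{b_i\}$, or $\{a_i,b_i\}$. Then $\widehat F=\bigoplus F_\Sigma\otimes\Lambda_\Sigma$ is a graded Lie subring of $F\otimes\Lambda$.

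If $\Sigma$ has degree $0$, then $F_\Sigma=0$ or $\Lambda_\Sigma\cong\Z$. So $\widehat F_0$ is finite, and $\widehat F$ has an ideal of finite index and derived length at most $k$. For each $i$ this ideal contains some $a_i\otimes(u_j-u_{j'})$ with $j\ne j'$. It therefore contains $[a_i,b_i]\otimes z_i$ and $y_i\otimes z_i$. Hence $\delta_k(y_1,\dots,y_w)\otimes z_1\cdots z_w=0$.
\end{proof}

Let $L$ be as in Proposition~\ref{poly}. A \emph{pair} consists of subgroups $A\le L_a$ and $B\le L_{-a}$. The index of a subpair $(A',B')$ is $|A:A'||B:B'|$. The pair is \emph{$h$-rich} if $[A',B']=[A,B]$ for all subpairs of index at most $p^h$.

\begin{lemma}\label{rich}
{\rm(a)} Every pair has an $h$-rich subpair of index at most $p^{hr}$.

{\rm(b)} A $2hr^2$-rich pair $(A,B)$ has an $h$-rich subpair $(A^*,B^*)$ with $[A^*,B^*]=[A,B]$ in which each member has at most $(h+1)r$ generators.
\end{lemma}

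\begin{proof}
(a) The subgroup $[A,B]\le L_0$ can decrease at most $r$ times.

(b) Choose $r$ elements of $A\times B$ whose commutators generate $Z=[A,B]$. Replace $A$ by the centralizer of the chosen elements of $B$, and vice versa. This subpair has index at most $p^{2r^2}$. Repeat until $h+1$ such systems have been chosen, and let them generate $A^*$ and $B^*$.

For a non-zero homomorphism $\lambda\colon Z\to\F_p$, the form $\lambda([a,b])$ on $A^*\times B^*$ has a non-singular diagonal submatrix of size $h+1$. So it does not vanish on a subpair of index at most $p^h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{poly}]
By Theorem~\ref{lie}(a) we may assume that $r\ge1$. Let $h_0$ be a polynomial in $r$, specified below. For every $a\ne0$ choose an $h_0$-rich subpair $(A_a,B_a)$ of $(L_a,L_{-a})$ of index at most $p^{h_0r}$. Put $Z_a=[A_a,B_a]$.

We claim that $\delta_k$ vanishes on any $w$ elements $[z_i,x_{i1},x_{i2},\dots]$, where $z_i\in\bigcup Z_a$ and, for each $i$, the $x_{il}$ are at most $w$ homogeneous elements. Fix the $x_{il}$, and list $w$ pairs, the $i$th being a pair $(A_a,B_a)$ with $z_i\in Z_a$. We shrink the pairs in $w$ steps without changing their commutator subgroups. After step $i$ they will all be $h_i$-rich.

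At step $i$, use Lemma~\ref{rich}(b) to replace all pairs except the $i$th by $h_i$-rich pairs whose members have at most $D=(h_i+1)r$ generators. Then replace the $i$th pair by the largest subpair on which all commutators split at $i$ vanish, for all values of the other $a_j,b_j$ in their pairs. This subpair has index at most $p^{crD^{2w}}$ with $c$ bounded. The step is therefore possible if
$$
h_{i-1}=2h_ir^2+h_i+crD^{2w}.
$$
With $h_w=0$ this defines $h_0$. After the last step all split commutators vanish. The claim follows from Lemma~\ref{split} by linearity.

Let $X_a$ be the centralizer in $A_a$ of a minimal generating set of $L_{-a}$ modulo $B_a$. Then $X=\sum_{a\ne0}X_a$ has index of the required form, and $[L_{-a},X_a]\le Z_a$. So every commutator of degree $0$ in homogeneous elements of $X$ lies in $\sum Z_a$. By Theorem~\ref{lie}(a), applied to a free Lie ring, a value of $\delta_k$ on $X$ is a sum of elements of the kind in the claim. Hence $\delta_{2k}$ vanishes on $X$.
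\end{proof}

\begin{corollary}\label{liecor}
Let $A$ be a Lie ring of $p$-power order with an automorphism $\f$ such that $\f^n=1$ and $\log_2|C_A(\f)|$ is small. Then $\delta_{3k}$ vanishes on a submodule of small corank in $L=A\otimes\OO$.
\end{corollary}

\begin{proof}
For $q=n|C_A(\f)|$ we have $(qL)^{(k)}=0$ by Theorem~\ref{lie}(c). By \eqref{rk}, the number $\log_2|(L/qL)_0|$ is small. Apply Proposition~\ref{poly} to $L/qL$, and take the $\OO$-span of the inverse image of the subgroup obtained.
\end{proof}

\section{Modules}\label{s4}

In this section $G$ is any finite $p$-group with an automorphism $\sigma$ such that $\sigma^e=1$, and $V$ is a finite $\OO[G\langle\sigma\rangle]$-module.

\begin{definition*}
The module $V$ has \emph{type $s$} if there is a set $S\subseteq\Z/e\Z$ of size $s$ such that $V_j$ has small rank for all $j\notin S$.
\end{definition*}

We also fix a Lie $\OO$-algebra $L\subseteq\End V$, possibly zero, which is normalized by $G\langle\sigma\rangle$ and satisfies $VL^t=0$. \emph{The polynomials in this section may depend on $t$, but the bounded numbers do not.} On $\End V$ the group acts by conjugation and $L$ acts by commutation. \emph{Invariant} means invariant under both $G\langle\sigma\rangle$ and $L$. The letter $R$ denotes an invariant commutative subalgebra of $\End V$ containing $1$.

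A property holds \emph{after refinement} if $V$ has a series of invariant submodules of bounded length such that the property holds for every factor. Here $L$, $R$ and their subsets are replaced by their images on that factor. The series of annihilators of $\mf a_1$, $\mf a_1\mf a_2,\dots$ gives the following.

\begin{remark}\label{ref}
Suppose that a product $\mf a_1\cdots\mf a_c$ of boundedly many invariant ideals of $R$ annihilates $V_j$. Then after refinement either $V_j=0$ or some $\mf a_i=0$.
\end{remark}

The first lemma is a linear variant of the argument behind Theorem~\ref{char}.

\begin{lemma}\label{inv}
Let $Y$ and $J$ be invariant submodules of $\End V$, and let $\mu$ be a multilinear associative polynomial of bounded degree $c$. If $\mu$ takes values in $J$ on an $\OO$-submodule of small corank in $Y$, then it does so on an invariant one.
\end{lemma}

\begin{proof}
Suppose that $\mu(Y_1,\dots,Y_c)\subseteq J$, where all the $Y_j$ have small corank. Fix $i$. The invariant closure $\overline Y_i$ of $Y_i$ is spanned modulo $Y_i$ by a small number of elements
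$$
[y,x_1,\dots,x_u]^g,\qquad y\in Y_i,\quad x_l\in L,\quad u<2t,\quad g\in G\langle\sigma\rangle .
$$
For $j\ne i$, replace $Y_j$ by the set of $z\in Y_j$ such that $[z^{g^{-1}},x_{l_1},\dots,x_{l_v}]\in Y_j$ for each of these elements and all $u\ge l_1>\dots>l_v\ge1$, $v\ge0$. This keeps the corank small, and does not change $Y_j$ if it is invariant.

Now $Y_i$ can be replaced by $\overline Y_i$: conjugate by $g^{-1}$, and use the Leibniz rule to move $x_u,\dots,x_1$ off the $i$th argument. Do this for $i=1,\dots,c$, and intersect the resulting submodules.
\end{proof}

The next proof uses Khukhro's device of representatives and centralizers of increasing levels \cite{kh90}.

\begin{lemma}\label{levels}
Let $X$ be a homogeneous $\OO$-submodule of $\End V$ such that $[X,X]$ has small rank and commutes with $X$. Fix $j$, and suppose that the image of $X_a^e$ in $\End V_j$ has small rank for every $a$. Put $c=e^2+1$. Then $X$ has a homogeneous submodule $X'$ of small corank such that

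{\rm(a)} any product of $c$ pairwise commuting homogeneous elements of $X'$ annihilates $V_j$;

{\rm(b)} $V_j[X',X']^c=0$.
\end{lemma}

\begin{proof}
For each $a$ choose a small number of products $u_1\cdots u_e$, with $u_i\in X_a$, that span the image of $X_a^e$. Let $X(0)_a$ consist of those $x\in X_a$ that commute with all these $u_i$ and satisfy $V_ju_1\cdots u_{e-1}x=0$ for all these products. It has small corank, and $V_jX_a^eX(0)_a=0$. Among $c$ homogeneous elements some $e+1$ have the same degree. So (a) holds for $X(0)=\bigoplus X(0)_a$.

Given $X(i)$, choose a set $F_i$ consisting of a small number of its homogeneous elements whose commutators span $[X(i),X(i)]$. Let $X(i+1)$ be the centralizer of $F_i$ in $X(i)$, and put $X'=X(c)$. Then $[X',X']^c$ lies in the span of the products
$$
x_0y_0\cdots x_{c-1}y_{c-1}=x_0\cdots x_{c-1}\,y_0\cdots y_{c-1},\qquad x_i,y_i\in F_i.
$$
These annihilate $V_j$, because the $x_i$ commute and lie in $X(0)$.
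\end{proof}

\begin{lemma}\label{smallwt}
If $V_j$ has small rank, then $R$ has an invariant ideal $\mf r$ of small corank such that $V_j\mf r^c=0$ for a bounded $c$.
\end{lemma}

\begin{proof}
Lemma~\ref{levels}(a), with $X=R$, gives an ideal $\mf y$ of small corank $\rho$ and a bounded $c_0$ such that $V_j\mf y^{c_0}=0$.

Put $P=\sum_{i\ge0}V_jL^i$. Among any $e$ homogeneous elements of $L$, some non-empty subfamily has total degree $0$. Modulo shorter products it can be moved to the front, where it maps $V_j$ into itself. Hence $P=\sum_{i<e}V_jL^i$. Since $[\mf y^{i+1},L]\subseteq\mf y^i$, we get $P\mf y^{c_1}=0$ for $c_1=c_0+e$. Thus $Pg\,\mf y_g^{c_1}=0$, where $\mf y_g=g^{-1}\mf yg$.

For $g\in G$ the element $\sum_{i=1}^eg^{\sigma^i}$ is a unit of the local ring $\OO G$ and commutes with $\sigma$. So it maps $V_j$ onto itself. Consequently $Ph\subseteq\sum_iPg^{\sigma^i}h$ for all $g,h\in G$. Each map $g\mapsto g^{\sigma^i}h$ is a bijection. Therefore, if $\Omega\subseteq G$ has density greater than $1-1/e$, then for every $h\in G$
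\begin{equation}\label{cover}
Ph\subseteq Pg_1+\dots+Pg_e\quad\text{for some }g_1,\dots,g_e\in\Omega.
\end{equation}

Put $u=e^2\rho$. Choose $f_1,\dots,f_u,g,h\in G$ independently and uniformly, and let $\mf z=\bigcap_i\mf y_{f_i}$. In any finite list of submodules of $R/\mf y_h$, at most $\rho$ fail to contain the intersection of the others. Indeed, those intersections are non-zero and independent modulo the intersection of the whole list. By symmetry, the probability that
\begin{equation}\label{near}
\mf z\subseteq\mf y_g+\mf y_h
\end{equation}
fails is at most $\rho/(u+1)<e^{-2}$. Fix the $f_i$ so that \eqref{near} fails for a proportion less than $e^{-2}$ of the pairs $(g,h)$.

Consider those $h$ for which the elements $g$ satisfying \eqref{near} have density greater than $1-1/e$. These $h$ themselves have density greater than $1-1/e$. For such an $h$, choose $g_1,\dots,g_e$ satisfying \eqref{cover} and \eqref{near}. With $c=2ec_1$ we have
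$$
\mf z^c\subseteq\mf y_{g_1}^{c_1}\cdots\mf y_{g_e}^{c_1}+\mf y_h^{c_1},
$$
so $Ph\,\mf z^c=0$. By \eqref{cover} again, $\mf z^c$ annihilates the invariant submodule $U=\sum_{h\in G}Ph$. Finally, apply Lemma~\ref{inv} to the product of $c$ variables with $J=\Ann_R(U)$, and let the resulting submodule generate $\mf r$.
\end{proof}

\begin{lemma}\label{comm}
Let $V$ have type $s$, with corresponding set $S$. After refinement, either $R$ has small rank or the support of $R$ lies in $S-i$ for some $i\in S$.
\end{lemma}

\begin{proof}
By Lemma~\ref{smallwt} and Remark~\ref{ref} we may assume that $V$ has support in $S$. For $i\in S$ let $\mf c_i$ be the least invariant ideal containing $\Ann_R(V_i)$. It contains $R_a$ whenever $i+a\notin S$. So it suffices to prove that $\mf c=\prod_{i\in S}\mf c_i$ annihilates $V$.

Let $W'\subseteq W$ be invariant submodules such that $G$ and $L$ act trivially on $W/W'$. Consider the homogeneous ideal
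$$
\mf d=\{r\in\mf c_i\mid W_ir\subseteq W'\mf c_i\},
$$
which contains $\Ann_R(V_i)$. Let $w\in W_i$, $r\in\mf d$, $g\in G$ and $x\in L$. Since $W'\mf c_i$ is invariant, it contains both $wg^{-1}rg\in(w+W')rg$ and $wrx-wxr$. Thus $\mf d$ is invariant, and $\mf d=\mf c_i$.

As $R$ is commutative, $W_i\mf c\subseteq W'\mf c$ for every $i\in S$. Hence $W\mf c\subseteq W'\mf c$. Since $V$ has a series whose factors are trivial for $G$ and $L$, we obtain $V\mf c=0$.
\end{proof}

The set $S-i$ contains $0$. A submodule with support in $S-i$ whose zero component has small rank therefore has type $s-1$. This is what makes induction on $s$ possible. We need a similar decrease for Lie algebras of class two.

\begin{lemma}\label{two}
Let $V$ have type $s\ge1$, and let $L_0$ have small rank. Let $X$ be an invariant ideal of $L$ such that $Z=[X,X]$ is centralized by $G$ and $L$. After refinement, either $V$ or $X/C_X(X)$ has type $s-1$.
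\end{lemma}

\begin{proof}
Let $R$ be generated by $Z$. All its homogeneous ideals are invariant. Let $S$ be the set corresponding to $V$.

By Lemma~\ref{smallwt}, after refinement either $V$ has support in $S$ or $R$ has small rank. In the second case apply Lemma~\ref{levels}(b) for each $j\notin S$, and refine again. Then either $V$ has support in $S$, or $[X',X']=0$ for some $X'$ of small corank. In the latter event $C_X(X)$ has small corank, since $Z$ has small rank, and we are done.

So let $V$ have support in $S$. By Remark~\ref{ref}, we may now assume that a homogeneous ideal of $R$ is zero whenever a bounded power of it annihilates some $V_i$ with $i\in S$. We use this boundedly many times, as follows. Put $\Delta=\{a\mid S+a=S\}$, a subgroup of $\Z/e\Z$.

(i) If $a\notin\Delta$, then $i+a\notin S$ for some $i\in S$, so $V_iZ_a=0$. We may therefore assume that $[X_a,X_b]=0$ unless $a+b\in\Delta$.

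(ii) Suppose that $2a\notin\Delta$. By (i), all commutators in $X_a+X_{-a}$ lie in $L_0$. Choose $i\in S$ with $i+a\notin S$. Then $V_iX_a=V_iX_{-a}^{e-1}=0$, so Lemma~\ref{levels}(b) applies to $X_a+X_{-a}$ and $V_i$. We may therefore assume that $[X'_a,X'_{-a}]=0$ for submodules $X'_{\pm a}\subseteq X_{\pm a}$ of small corank. If $2a\in\Delta$, put $X_a'=X_a$.

(iii) Put $\mf z_a=[X_a',X]R$. If $i+a\notin S$ and $i-a\notin S$ for some $i\in S$, then $V_i\mf z_a=0$ by (i). For such $a$ we may assume that $\mf z_a=0$.

Let $E=\{a\ne0\mid\mf z_a\ne0\}$. If $|E|<s$, then $X/C_X(X)$ has type $s-1$. Suppose that $|E|\ge s$. We show that a product of some of the $\mf z_a$, $a\in E$, is zero. A refinement then decreases $|E|$, and at most $e$ repetitions finish the proof.

For $i\in S$, map $E$ to $S\setminus\{i\}$ by sending $a$ to $i+a$ if this lies in $S$, and to $i-a$ otherwise. This is possible by (iii). The map is not injective, so there is $a_i$ such that
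$$
\pm a_i\in E,\qquad i+a_i\notin S,\qquad i-a_i\in S.
$$
In particular, $2a_i\notin\Delta$. We can therefore choose a subset $B=-B$ of $\{\pm a_i\mid i\in S\}$ that contains exactly one element of each coset $\pm a_i+\Delta$.

Take $y_b\in X_b'$ for $b\in B$. These elements commute, by (i) and (ii), and every $V_i$ is annihilated by one of them. So $\prod_{b\in B}y_b=0$. A homogeneous element $x_b\in X$ of degree in $-b+\Delta$ commutes with $Z$ and with all $y_{b'}$, $b'\ne b$. Taking commutators with the $x_b$ in turn, we get $\prod_b[y_b,x_b]=0$. By (i) this means that $\prod_{b\in B}\mf z_b=0$.
\end{proof}

To apply Lemma~\ref{comm} to abelian subgroups, we must pass from the additive to the multiplicative group of $R$.

\begin{lemma}\label{mult}
Suppose that $R$ is local, with maximal ideal $\mf m$ and with support in a set $S$. Put $T=1+\mf m$. Then $T\otimes_{\Z_p}\OO$ has a series of $G\langle\sigma\rangle$-submodules of bounded length in which each factor has support in one of the sets $p^iS$.
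\end{lemma}

\begin{proof}
Put $S^\circ=\bigcap_ip^iS$. If $a\notin S^\circ$, then some multiple of $a$ is outside $S$, so $R_a^e=0$. The ideal $\mf n$ generated by these $R_a$ thus satisfies $\mf n^c=0$ with $c=e^2$.

Since $pS^\circ=S^\circ$, the idempotent $\pi$ projecting onto the components outside $S^\circ$ lies in $\Z_p\langle\sigma\rangle$. It annihilates $R/\mf n$. Filtering by powers of $\mf m$, we see that $\pi$ maps the multiplicative group $T$ into $1+\mf n$. In the same way it maps $1+\mf m[\xi]$ into $1+\mf n[\xi]$, where $\xi$ is an indeterminate fixed by $G\langle\sigma\rangle$.

Let $\widetilde T$ be the finite subgroup of $1+\mf m[\xi]$ generated by the elements $1+x\xi$ with $x$ in a $G$-conjugate of $\mf n$. The substitution $\xi=1$ is an equivariant homomorphism $\widetilde T\to T$ whose cokernel is annihilated by $\pi$. So it suffices to find the required series for $\widetilde T\otimes\OO$.

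Let $\widetilde T_i$ consist of the elements congruent to $1$ modulo $\xi^i$. The coefficient of $\xi^i$ embeds $\widetilde T_i/\widetilde T_{i+1}$ in the additive group of $R$. Furthermore, $R\otimes_{\Z_p}\OO$ is a direct sum of at most $e$ Galois twists of $R$, each with support in some $p^jS$. It remains to show that $\pi$ annihilates $\widetilde T_N$ for $N=ec^2$.

For a generator, $(1+x\xi)^\pi$ is a product of powers of the $e$ elements $1+x^{\sigma^i}\xi$. Since $x^c=0$, it has degree less than $ec$ in $\xi$. It also lies in $1+\mf n[\xi]$. As $\mf n^c=0$, every product of such polynomials has degree less than $N$. Hence, for $f\in\widetilde T_N$, the element $f^\pi\in\widetilde T_N$ equals $1$.
\end{proof}

\section{Groups}\label{s5}

We begin with $p$-groups, where most of the work lies.

\begin{proposition}\label{pgp}
If $G$ is an admissible $p$-group and $V$ is a finite $\OO[G\langle\sigma\rangle]$-module of type $s$, then $G/C_G(V)$ is good.
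\end{proposition}

The proof is by induction on $s\le e$. The base combines powerful groups with Kreknin's theorem, as in \cite{sha,kh93}.

\begin{lemma}\label{base}
Proposition~\ref{pgp} holds for $s=0$.
\end{lemma}

\begin{proof}
If $m=1$, then $V=0$. Let $m>1$. By \eqref{F} we may assume that $C_G(\f)\ne1$, so that $p\le m$. After inducing $V$ to $G\langle\f\rangle$ and factoring out the kernel, we may assume that $\f$ acts on $V$ and that $G$ acts faithfully.

Write $V=\Z_p^d/W$ with $d$ small. The ring $\widetilde E$ of matrices in $M_d(\Z_p)$ preserving $W$ maps onto $E=\End_{\Z}V$, and units lift to units. For $i\ge1$ the numbers $p^{2i}/i!$ and $p^{2i}/i$ lie in $p^2\Z_p$. So $\exp$ and $\log$ induce mutually inverse bijections between $p^2E$ and $1+p^2E$.

The subgroup $G\cap(1+p^2E)$ has index at most $p^{2d^2}$ in $G$. Its inverse image in $1+p^2\widetilde E$ is a torsion-free pro-$p$ group of rank at most $d^2$. This inverse image has a characteristic open powerful subgroup $\widetilde Q$ of index at most $p^{d^2(2\log_2d+2)}$. The group $\widetilde Q$ is uniform, so $\mf g=\log\widetilde Q$ is a Lie algebra over $\Z_p$. For these facts see \cite[Chs.~3, 4, 5 and~9]{ddms}.

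The image $Q$ of $\widetilde Q$ is normal in $G\langle\f\rangle$. The Lie ring $\log Q$ is the image of $\mf g$, and $\f$ has $|C_Q(\f)|\le m$ fixed points on it. Put $q=p^2n|C_Q(\f)|$. By Theorem~\ref{lie}(c), $(q\mf g)^{(k)}$ maps to zero in $E$.

If $\mf h$ is $p^2$ times a Lie subalgebra of $M_d(\Z_p)$, then so is $[\mf h,\mf h]$. The Campbell--Hausdorff formula shows that $\exp\mf h$ is a group with commutators in $\exp[\mf h,\mf h]$. Hence $Q^q$, the image of $\exp(q\mf g)$, has derived length at most $k$. Its index in $Q$ is at most $q^{d^2}$.
\end{proof}

Now let $s\ge1$, and assume the proposition for type $s-1$. Let $\rho$ be a small number. Let $M$ be the intersection of the kernels in $G$ of all $G\langle\sigma\rangle$-modules having at most $s-1$ components of rank greater than $\rho$. Define $M_0\le M$ in the same way from $M\langle\sigma\rangle$-modules, and put
$$
M_1=\bigcap_{g\in G}M_0^g,\qquad M_2=[M_1,M_1].
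$$
Twisting by $\tau$ preserves these classes of modules, so all four subgroups are $\f$-invariant. By induction and Lemma~\ref{good}(b), the groups $G/M$, $M/M_0$ and then $M/M_1$ are good. Hence $G/M_2$ is good.

The modules of type $s-1$ that occur below come from \S\,\ref{s4}, with bounds independent of $\rho$. We take $\rho$ at least as large as all those bounds. Thus $M$ acts trivially on each such $G\langle\sigma\rangle$-module, and $M_1$ acts trivially on each such $M\langle\sigma\rangle$-module.

\begin{lemma}\label{solv}
Let $U$ be a module of type $s$, and let $L\subseteq\End U$ be as in \S\,\ref{s4}. Suppose that $L_0$ has small rank and that $\delta_{3k}$ vanishes on a submodule of small corank in $L$. Then $U[L,{}_vM_2]^C=0$, where $v=6k+1$ and $C$ is bounded independently of $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{inv}, $L$ has an invariant ideal of small corank and derived length at most $3k$. This ideal contains $[L,M]$. So it suffices to show, by induction on $d\le3k$, that if $L^{(d)}=0$, then a bounded power of $[L,{}_{2d}M_2]$ annihilates $U$. This can be checked after refinement. We use two observations.

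(i) After refinement, $M$ centralizes any given abelian invariant ideal $Y$. Indeed, apply Lemma~\ref{comm} to the algebra generated by $Y$. Since $Y_0$ has small rank, $Y$ acquires type $s-1$.

(ii) If a subgroup $A\le G$ centralizes an ideal $Y$, then so does the ideal generated by $[L,A]$. Indeed, $[x^a-x,y]=[x,y]^a-[x,y]=0$, and the centralizer of $Y$ is an ideal.

By (i) we may assume that $M$ centralizes $L^{(d-1)}$. This settles the case $d=1$. For $d\ge2$, let $K$ be the ideal generated by $[L,M]$, and put $X=K^{(d-2)}$. By (ii), $[X,X]$ is centralized by $K$ as well as by $M$.

Apply Lemma~\ref{two} with $M,K$ in place of $G,L$. On each factor of the resulting series, $M_1$ acts trivially either on the factor itself or on the corresponding $X/C_X(X)$. In both cases $Z_1=[[X,M_1],X]$ annihilates the factor. So a bounded power of $Z_1$ annihilates $U$.

From now on we refine with respect to $G$ and $K$. Since $Z_1$ is $G\langle\sigma\rangle$-invariant and central in $K$, the series $UZ_1^i$ allows us to assume that $Z_1=0$. Then $[X,M_1]$ lies in the abelian invariant ideal $C_X(X)$ of $K$. By (i) we may assume that $[X,M_1,M_1]=0$, so that $M_2$ centralizes $X$.

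By (ii), the ideal $K_1$ of $K$ generated by $[K,M_2]$ centralizes $X\supseteq K_1^{(d-2)}$. Thus $K_1^{(d-1)}=0$. As $[L,M_2,M_2]\subseteq K_1$, the induction hypothesis applied to $K_1$ completes the proof.
\end{proof}

For a normal $\f$-invariant subgroup $N$ of $G$, let $\ell(N)$ be the least $i$ such that $[V,{}_iN]=0$.

\begin{lemma}\label{ineq}
There are bounded numbers $c$ and $u$ such that, for every such $N$,
$$
\text{\rm(a)}\ \ \ell([N,{}_uM])\le c\,\ell(N'),\qquad
\text{\rm(b)}\ \ \ell([N,{}_vM_2])\le\frac{C}{C+1}\,\ell(N)+C.
$$
\end{lemma}

\begin{proof}
Let $W$ be any submodule of $V$.

(a) Apply Lemma~\ref{comm} to $W/[W,N']$, with $L=0$ and with $R$ generated by the image of $N$. Consider one factor, and let $\overline N$ be the image of $N$ on it. If $R$ has small rank, then $M$ centralizes $R$ and hence $\overline N$.

Otherwise $R$ has support in a set of size $s$ that contains $0$. As a quotient of $\OO N$, the ring $R$ is local and $\overline N\le1+\mf m$. By Lemma~\ref{mult}, and by \eqref{rk} applied to $N/N'$, the module $\overline N\otimes\OO$ has a series of bounded length with factors of type $s-1$. So $[\overline N,{}_uM]=1$ for a bounded $u$.

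It follows that $[W,{}_c[N,{}_uM]]\le[W,N']$ for a bounded $c$. Taking $W=[V,{}_iN']$ for $i=0,1,\dots$ gives (a).

(b) Form the truncated associated Lie ring and module
$$
A=\bigoplus_{i=1}^C\gamma_i(N)/\gamma_{i+1}(N),\qquad
U=\bigoplus_{i=0}^C[W,{}_iN]/[W,{}_{i+1}N].
$$
Here $x\gamma_{i+1}(N)$ acts as $x-1$ and raises the index of a summand by $i$. The module $U$ has type $s$, and $|C_A(\f)|\le m^C$. By \eqref{rk} and Corollary~\ref{liecor}, the image $L$ of $A\otimes\OO$ in $\End U$ satisfies the hypotheses of Lemma~\ref{solv}, with $t=C+1$. This choice of $t$ is legitimate because $C$ does not depend on $t$.

Applying that lemma to the first summands of $U$ and $A$, we get
$$
[W,{}_C[N,{}_vM_2]]\le[W,{}_{C+1}N].
$$
Iteration gives $\ell([N,{}_vM_2])\le C\lceil\ell(N)/(C+1)\rceil$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pgp}]
Put $\ell_a=\ell(\gamma_a(M_2))$ and $\vartheta=C/(C+1)$. Lemma~\ref{ineq} gives
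$$
\ell_{a+u}\le c\,\ell_{2a},\qquad\ell_{a+v}\le\vartheta\ell_a+C\qquad(a\ge1).
$$
Let $a_i=2u+2^i$. The first inequality shows that $\ell_{a_i}\le c\,\ell_{a_{i+1}}$. Together with the second it yields
$$
\ell_{a_0}\le c^i\ell_{a_i}\le c^i\vartheta^{\lfloor(2^i-1)/v\rfloor}\ell_{a_0}+c^iC(C+1).
$$
For some bounded $i$, the coefficient of $\ell_{a_0}$ on the right is at most $1/2$. Hence $\ell_{a_0}$ is bounded, and $\gamma_{a_0}(M_2)$ acts on $V$ as a nilpotent group of bounded class. Since $G/M_2$ is good, so is $G/C_G(V)$.
\end{proof}

\begin{corollary}\label{nilp}
Admissible nilpotent groups are good, and \eqref{F} holds.
\end{corollary}

\begin{proof}
Every module has type $e$, so a faithful module shows that admissible $p$-groups are good. Lemma~\ref{good}(b) extends this to nilpotent groups. For $m=1$ the Fitting height of an admissible group is bounded, by Dade's theorem \cite{dad}. Applying the first assertion to the factors of the Fitting series gives \eqref{F}.
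\end{proof}

We turn to soluble groups, and may assume from now on that $m>1$. Modules will be finite-dimensional modules for $G\langle\f\rangle$ over algebraically closed fields of positive characteristic.

\begin{definition*}
For a divisor $d$ of $n$, let $\mu_d(V)$ be the largest dimension of a $\f^d$-invariant subspace $U$ such that the sum $U+U\f+\dots+U\f^{d-1}$ is direct. The module $V$ has \emph{width $s$} if $\mu_d(V)$ is small for all divisors $d>s$.
\end{definition*}

Sections of a module of width $s$ have width $s$, since as $\langle\f\rangle$-modules they are isomorphic to submodules. Let $f_s$ be the least common multiple of the polynomials $x^d-1$, $1\le d\le s$, over the field in question.

\begin{lemma}\label{width}
If $s\ge1$ and both $C_W(\f)$ and $Wf_s(\f)$ have small dimension, then $W$ has width $s-1$.
\end{lemma}

\begin{proof}
Let $d\ge s$ divide $n$, and let $U$ be as in the definition. The operator $\f^d$ has an eigenspace in $U$ of dimension $t\ge\dim U/n$, with eigenvalue $\zeta$, say. So $W$ contains a direct sum of $t$ cyclic $\langle\f\rangle$-modules with minimal polynomial $x^d-\zeta$. Suppose that $t$ exceeds both small dimensions. Then $\zeta\ne1$ and $x^d-\zeta$ divides $f_s$.

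Write $d=p^ad'$, where $p$ is the characteristic and $p\nmid d'$. The roots of $x^d-\zeta$ have multiplicity $p^a$ and form a non-trivial coset of the group of $d'$th roots of unity. This coset contains a generator $\eta$ of the cyclic group that it generates, and the order of $\eta$ exceeds $d'$. Now $(x-\eta)^{p^a}$ divides $x^{d_1}-1$ for some $d_1\le s$. This forces $d_1>p^ad'=d$, a contradiction.
\end{proof}

\begin{proposition}\label{sol}
If $G$ is admissible and $V$ has width $s$, then $G/C_G(V)$ is good.
\end{proposition}

\begin{proof}
We use induction on $s\le n$. Let $p$ be the characteristic. The elements acting trivially on all composition factors of $V$ induce a $p$-group. By Corollary~\ref{nilp} and Lemma~\ref{good} we may therefore assume that $V$ is irreducible and that $G$ is faithful. Then $G$ is completely reducible and $O_p(G)=1$.

By Mal'cev's theorem, a completely reducible soluble linear group of degree $d$ has an abelian normal subgroup of index at most $d!\,(d^2(d^2)!)^d$; see \cite[Ch.~3]{weh}. This settles the case $s=0$.

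Let $s\ge1$, and let $q\ne p$ be a prime. Let $N$ be a critical subgroup of $O_q(G)$ \cite[Theorem~5.3.11]{gor}. Thus $N$ is characteristic, $\Phi(N)\le Z(N)$, and a $q'$-automorphism of $O_q(G)$ that is trivial on $N$ is trivial. Put $Y=\Omega_1(Z(N))$, so that $N'\le Y$.

The characters of $Y$ occurring in $V$ generate its character group. At most $d\mu_d(V)$ of them have $\f$-orbits of length $d$. So all but a small number are annihilated by $f_s(\f)$, and by duality $Yf_s(\f)$ has small dimension. By Lemma~\ref{width}, $Y\otimes\overline{\F}_q$ has width $s-1$. By induction, $G/M$ is good, where now $M=C_G(Y)$.

Let $\lambda$ be a character of $Y$ occurring in $V$, with eigenspace $V_\lambda$ and $\f$-orbit of length $d$. Put
$$
\theta=\f^d,\qquad N_\lambda=\{x\in N\mid\lambda([x,N])=1\},\qquad E=N/N_\lambda .
$$
Then $E$ is a non-degenerate symplectic space over $\F_q$, on which $M$ and $\theta$ act by isometries. Let $\mathcal T$ consist of the identity operator and the operators $\theta^j-1$ with $1\le j\le s/d$. We claim that $ET$ has small dimension for some $T\in\mathcal T$.

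Choose a small integer $t$ such that $2^{t-1}>n+n\sum_{d'>s}\mu_{d'}(V)$. Suppose that $\dim ET>2n(n+1)t+2n$ for all $T\in\mathcal T$. Let $A$ be a $\theta$-invariant totally isotropic subspace with $\dim A\le n(n+1)t$. The conditions
$$
x\in A^\perp,\qquad(x,x\theta^i)=0\quad(1\le i<n)
$$
form a system of total degree at most $\dim A+2n$, satisfied by $x=0$. By Warning's theorem \cite{war}, it has at least $q^{\dim E-\dim A-2n}$ solutions. For a given $T\in\mathcal T$, at most $q^{\dim E-\dim ET+\dim A}$ vectors satisfy $xT\in A$. So there is a solution with $xT\notin A$.

Adjoining its $\theta$-orbit to $A$ preserves isotropy, increases $\dim AT$, and increases $\dim A$ by at most $n$. Starting from $A=0$, in at most $(n+1)t$ steps we obtain $A$ with $\dim AT\ge t$ for all $T\in\mathcal T$.

The inverse image of $A$ in $N$ acts on $V_\lambda$ as an abelian group. Let $\Omega$ be the set of its linear characters occurring there. Conjugation by $N$ multiplies these by arbitrary characters of $A$, so $\Omega$ is a union of cosets of the character group of $A$. In particular, $|\Omega|\ge2^t$. For $j\le s/d$, the proportion of each coset fixed by $\theta^j$ is at most $|A(\theta^j-1)|^{-1}\le2^{-t}$.

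Hence at least $2^{t-1}$ elements of $\Omega$ have $\theta$-orbits of lengths $j>s/d$. But there are at most $\mu_{dj}(V)$ orbits of length $j$, as one sees by summing the eigenspaces of orbit representatives. This contradicts the choice of $t$ and proves the claim.

The $M\langle\f\rangle$-module $W=N/\bigcap_iN_\lambda^{\f^i}$ embeds, as a $\langle\theta\rangle$-module, in a sum of $d$ copies of $E$. By the claim, $Wf_s(\f)$ has small dimension. By Lemma~\ref{width} and induction, $M/C_M(W)$ is good. Since $\bigcap_\lambda N_\lambda=Z(N)$, Lemma~\ref{good} shows that $G/D_q$ is good, where $D_q=C_M(N/Z(N))$.

The $q'$-elements of $D_q$ centralize $Y$, hence $Z(N)$, hence $N$ and $O_q(G)$. Put $D=\bigcap_qD_q$. Then $G/D$ is good, by Lemma~\ref{good}(b). Moreover, $D/C_D(F(G))$ is nilpotent and $C_D(F(G))\le F(G)$. So $D$ is good by Corollary~\ref{nilp}, and therefore so is $G$.
\end{proof}

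\begin{proof}[Proof of Theorem~\ref{main}]
By Hartley's theorem \cite{har} we may replace $G$ by its soluble radical, which is admissible. If $m=1$, the result is \eqref{F}. Let $m>1$. Every module has width $n$, so Proposition~\ref{sol}, applied to a faithful module, shows that $G$ is good. By Theorem~\ref{char}, $G$ has a characteristic subgroup $H$ of bounded derived length with $\log_2|G:H|$ small. Every small number is at most $(\log_2m)(\log_22m)^{c}$ for a bounded $c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lf}]
We may assume that the bounds in Theorem~\ref{main} are non-decreasing. For each finite subgroup containing the given element, consider the set of its normal subgroups that satisfy these bounds. These sets are finite and non-empty, and they form an inverse system under intersection. An element of the inverse limit gives a normal subgroup of $G$ satisfying the same bounds. Theorem~\ref{char} then gives a characteristic one.
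\end{proof}

\begin{remark}\label{sharp}
Let $A$ be a finite soluble group of derived length greater than $f(n)$, and let $\f$ cyclically permute the $n$ blocks of $G=(A^t)^n$. Then $m=|A|^t$. A subgroup of derived length at most $f(n)$ has proper projection to every copy of $A$. Its index is therefore at least $2^{tn}=m^{\varepsilon}$, where $\varepsilon>0$ does not depend on $t$. So the best possible form of the estimate in Theorem~\ref{main} would be $m^{c(n)}$. Our proof does not give this: powers of $\log m$ are lost already in Lemmas~\ref{good} and~\ref{base}.
\end{remark}

\end{document}
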